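\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\def\ZZ{\mathbb Z}
\def\RR{\mathbb R}
\def\Ascr{\mathcal A}
\def\Dscr{\mathcal D}
\def\Nscr{\mathcal N}
\def\Tscr{\mathcal T}
\def\Vscr{\mathcal V}
\def\Mod{\operatorname{Mod}}
\def\PMod{\operatorname{PMod}}
\def\Stab{\operatorname{Stab}}
\def\Prob{\operatorname{Prob}}
\def\eps{\varepsilon}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{definition}[lemma]{Definition}

\title{Hurwitz stabilizers over hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A homomorphism from the fundamental group of a compact surface to a hyperbolic group is called incompressible if every essential simple closed curve is sent to an element of infinite order. We prove that its stabilizer in the mapping class group is finitely presented and virtually has a finite classifying space, and that one can decide whether two such homomorphisms lie in the same orbit. In particular the Hurwitz stabilizer of an incompressible tuple over any hyperbolic group has a finite classifying space and a computable generating set, and normalizers of closed surface subgroups of hyperbolic groups are of type $F_\infty$. Both finite generation and decidability fail if either hypothesis is dropped. The proof compares the Ptolemy inequality in a hyperbolic group with the Ptolemy relation between lambda lengths.
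\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of results}
Let $\Gamma$ be a group and $n\ge 2$. The Hurwitz action of the braid group $B_n$ on $\Gamma^n$ is given by
\[
\sigma_i(t_1,\ldots,t_i,t_{i+1},\ldots,t_n)=(t_1,\ldots,t_{i+1},t_{i+1}^{-1}t_it_{i+1},\ldots,t_n).
\]
When $\Gamma$ is free and the $t_i$ are taken from a basis, repetitions being allowed, Nordskova and Van den Bergh \cite{NV} determine the orbit and the stabilizer of $t=(t_1,\ldots,t_n)$. The stabilizer is the Young subgroup generated by the Birman--Ko--Lee generators $a_{ij}$ with $t_i=t_j$. For other tuples stabilizers are hard to control; see \cite{BDM} for a recent account in the case of Coxeter groups. One cannot expect a formula for an arbitrary tuple, but the following two problems always make sense.
\begin{enumerate}
\item[(P1)] Is the stabilizer of $t$ finitely generated, or finitely presented? Does it have a finite classifying space?
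\item[(P2)] Can one compute generators for it, and decide whether a second tuple lies in the orbit of $t$?
\end{enumerate}
We answer both for all Gromov hyperbolic groups, under one hypothesis on the tuple. Call $t$ \emph{incompressible} if $s_1\cdots s_k$ has infinite order for every $s$ in the orbit of $t$ and every $2\le k\le n$.

\begin{example}
If a homomorphism $\Gamma\to\RR$ is positive on all the $t_i$, then $t$ is incompressible. This covers the tuples of \cite{NV}, and more generally all tuples of conjugates of non-trivial positive words in a free group.
\end{example}

\begin{theorem}\label{th:hurwitz}
Let $\Gamma$ be a hyperbolic group.
\begin{enumerate}
\item\label{it:h1} The stabilizer in $B_n$ of an incompressible tuple $t\in\Gamma^n$ has a finite classifying space. In particular it is finitely presented.
\item\label{it:h2} The incompressible $n$-tuples with a given product and with entries in given conjugacy classes lie in finitely many orbits.
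\item\label{it:h3} There is an algorithm which, given incompressible tuples $t,t'\in\Gamma^n$, decides whether they lie in the same orbit and computes generators of the stabilizer of $t$.
\end{enumerate}
\end{theorem}

Nothing is assumed about the subgroup generated by the $t_i$. It need not be quasiconvex or finitely presented. On the other hand \eqref{it:h1} and \eqref{it:h3} are false for arbitrary tuples over hyperbolic groups, and they are false for incompressible tuples over the product of a hyperbolic group with $\ZZ$ (see \S\ref{sec:sharp}).

\medskip

A tuple is a homomorphism from the fundamental group of a disk with $n$ holes, and Theorem \ref{th:hurwitz} is deduced from a statement about all surfaces. Let $\Sigma$ be a compact connected oriented surface with $\chi(\Sigma)<0$, possibly closed. A simple closed curve is \emph{essential} if it is neither null-homotopic nor peripheral. A homomorphism $f:\pi_1\Sigma\to\Gamma$ is \emph{incompressible} if it sends every essential simple closed curve to an element of infinite order. The mapping class group $\Mod(\Sigma)$ acts on the set of $\Gamma$-conjugacy classes $[f]$.

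\begin{theorem}[Theorem \ref{th:main}]\label{th:intro}
If $\Gamma$ is hyperbolic and $f$ is incompressible, then the stabilizer of $[f]$ in $\Mod(\Sigma)$ is finitely presented and has a finite index subgroup with a finite classifying space. Whether two incompressible homomorphisms lie in the same orbit is decidable.
\end{theorem}

This already has content when $f$ is injective. Recall that a group is \emph{of type $F_\infty$} if it has a classifying space with finitely many cells in each dimension.

\begin{corollary}\label{cor:normalizer}
Let $K$ be a subgroup of a hyperbolic group $\Gamma$ which is isomorphic to the fundamental group of a closed orientable surface of genus at least two. Then the normalizer of $K$ in $\Gamma$ is of type $F_\infty$.
\end{corollary}

\subsection{Earlier work}
The closest result is due to Magee and Puder \cite{MP}. They construct a finite classifying space for the stabilizer of an incompressible map from a surface with boundary to a wedge of circles. So for free $\Gamma$, Theorem \ref{th:hurwitz}\eqref{it:h1} is essentially theirs. Their complex, like the arc diagrams of \cite{NV}, is built from preimages of points in a graph, and these are not available for a general hyperbolic group.

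Finiteness of the number of orbits is classical for closed surfaces. It goes back to Thurston \cite[\S8.8]{Th} for hyperbolic $3$-manifolds, and to Gromov \cite{Gr} and Delzant \cite{De} for hyperbolic groups. We include it because it comes at no extra cost. The new statements are those about the stabilizer and the algorithm. They require a version of Thurston's argument which works in families of arbitrary dimension.

In Thurston's argument one straightens a triangulation and obtains a hyperbolic metric on $\Sigma$ in which every curve is at least as long as its image. One-parameter families of straightened surfaces are a standard tool in dimension three \cite{Ca}. Such dominating hyperbolic metrics are studied for negatively curved Riemannian targets in \cite{GKW,DT,Tho}, and Tholozan \cite{Tho} describes the space of strictly dominating ones by means of harmonic maps. In place of a curvature bound we use the Ptolemy inequality of Nica and \v Spakula \cite{NS}, which we compare with Penner's Ptolemy relation \cite{Pe}. The step which makes families possible is Proposition \ref{prop:polygon}, a statement about a single polygon.

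The method gives no closed formula for generators and no bound on the distortion of the stabilizer. We make no claim that the algorithm is efficient.

\section{Preliminaries and statement of the main result}

\subsection{Hyperbolic groups}\label{sec:hyp}
Until \S\ref{sec:sharp}, $\Gamma$ is a fixed hyperbolic group with a fixed finite generating set. We write $Z(\cdot)$ for centralizers in $\Gamma$. We use the following facts.

\begin{enumerate}
\item[(H1)] There is a left invariant metric $d$ on $\Gamma$, quasi-isometric to the word metric, such that for all $g_1,g_2,g_3,g_4\in\Gamma$
\[
e^{d(g_1,g_3)+d(g_2,g_4)}\le e^{d(g_1,g_2)+d(g_3,g_4)}+e^{d(g_1,g_4)+d(g_2,g_3)}.
\]
For non-elementary $\Gamma$ a multiple of the Green metric has this property \cite{NS}. In general one restricts such a metric from $\Gamma\ast F_2$.

\item[(H2)] Put $|g|=\lim_m d(1,g^m)/m$. There is $\tau>0$ with $|g|\ge\tau$ for all $g$ of infinite order \cite[III.$\Gamma$.3]{BH}.

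\item[(H3)] The centralizer of a finite subset of $\Gamma$ is quasiconvex, hence hyperbolic. If $c$ has infinite order then $\langle c\rangle$ has finite index in $Z(c)$. A hyperbolic group has a contractible Rips complex and is of type $F_\infty$ \cite[III.$\Gamma$.3--4]{BH}.

\item[(H4)] For every $D$ there is a constant $C$, computable from $D$, with the following property. If $F\subset\Gamma$ is finite and $|g|\le D$ for all $g\in F\cup F^2$, then some conjugate of $F$ consists of elements of word length at most $C$ \cite[Theorem 1.4]{BF}.

\item[(H5)] One can decide whether two finite tuples in $\Gamma$ are simultaneously conjugate, find a conjugator if they are, and compute generators for the centralizer of a tuple \cite{BuH}.
\end{enumerate}

\subsection{Finiteness properties}\label{sec:fin}
Type $F_\infty$ is inherited by subgroups and overgroups of finite index. If $K$ is a normal subgroup of $G$ and $K$ is of type $F_\infty$, then $G$ is of type $F_\infty$ if and only if $G/K$ is \cite[\S7.2]{Ge}. We also need two standard consequences of Wall's theory \cite{Wa}.

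\begin{lemma}\label{lem:dominate}
Let $G$ act on a contractible CW complex $Y$, permuting the cells freely. Let $G$ also act on a simplicial complex $\Nscr$ with finitely many orbits of simplices and with simplex stabilizers of type $F_\infty$. If there is a $G$-map $Y\to\Nscr$, then $G$ is of type $F_\infty$.
\end{lemma}

\begin{proof}
The space $(\Nscr\times Y)/G$ is homotopy equivalent to a complex with finite skeleta \cite[\S6.1]{Ge}. The graph of the given map exhibits the classifying space $Y/G$ as a retract of it. By \cite{Wa}, $Y/G$ is then also homotopy equivalent to a complex with finite skeleta.
\end{proof}

\begin{lemma}\label{lem:typeF}
A torsion free subgroup $H$ of type $F_\infty$ of a mapping class group or of a braid group has a finite classifying space.
\end{lemma}

\begin{proof}
Braid groups embed in mapping class groups of punctured spheres, so we may assume that $H$ acts freely and properly on a Teichm\"uller space. Then $H$ has finite cohomological dimension, and its classifying space is finitely dominated. Mapping class groups and their subgroups satisfy the Farrell--Jones conjecture \cite{BB}, so $\widetilde K_0(\ZZ H)=0$. Hence the finiteness obstruction of \cite{Wa} vanishes.
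\end{proof}

\subsection{The Hurwitz action}\label{sec:hurwitz}
We write $\Mod(\Sigma)$ for the group of isotopy classes of orientation preserving homeomorphisms of $\Sigma$, with no condition on the boundary. The subgroup preserving each boundary component is $\PMod(\Sigma)$. Mapping classes act on conjugacy classes of homomorphisms by $\phi[f]=[f\circ\phi_*^{-1}]$.

Let $\Sigma$ be a disk with $n$ holes. A tuple $t$ defines a homomorphism $f_t$ which sends the standard generators of $\pi_1\Sigma$ to the $t_i$. The full twist $\Delta^2$ acts on $t$ by simultaneous conjugation by $t_1\cdots t_n$. The group $B_n/\langle\Delta^2\rangle$ is the subgroup of $\Mod(\Sigma)$ preserving the outer boundary, and its action on the classes $[f_t]$ is induced by the Hurwitz action \cite[Ch.~9]{FM}. Every essential simple closed curve is the image under a braid of the round curve about the first $k$ holes, for some $2\le k<n$. Therefore $t$ is incompressible if and only if $f_t$ is incompressible and $t_1\cdots t_n$ has infinite order.

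\subsection{Main result}

\begin{theorem}\label{th:main}
Let $\Gamma$ be hyperbolic and let $\Sigma$ be a compact connected oriented surface with $\chi(\Sigma)<0$.
\begin{enumerate}
\item\label{it:m1} If $f:\pi_1\Sigma\to\Gamma$ is incompressible, then $\Stab_{\Mod(\Sigma)}[f]$ is of type $F_\infty$. Each of its torsion free subgroups of finite index has a finite classifying space.
\item\label{it:m2} The incompressible classes $[f]$ which send the boundary components to prescribed conjugacy classes lie in finitely many $\Mod(\Sigma)$-orbits.
\item\label{it:m3} There is an algorithm which, given incompressible $f$ and $f'$, decides whether $\phi[f]=[f']$ for some $\phi\in\Mod(\Sigma)$, finds such a $\phi$ if there is one, and computes generators of the stabilizer of $[f]$. The same holds for any group between $\PMod(\Sigma)$ and $\Mod(\Sigma)$.
\end{enumerate}
\end{theorem}

Parts \eqref{it:m1} and \eqref{it:m2} are proved in \S\ref{sec:proof}, and part \eqref{it:m3} in \S\ref{sec:algo}.

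\section{Ptolemy functions}

\subsection{Exact and strict functions}
Let $I$ be a cyclically ordered set. We consider positive functions $x=(x_{ij})$ on unordered pairs of distinct elements of $I$. We call $x$ \emph{exact} if
\begin{equation}\label{eq:ptolemy}
x_{ik}x_{jl}=x_{ij}x_{kl}+x_{il}x_{jk}
\end{equation}
for all distinct $i,j,k,l$ in cyclic order. We call it \emph{strict} if the left hand side is always strictly smaller than the right hand side.

For $i,j,l$ in cyclic order put
\[
h_i(j,l)=\frac{x_{jl}}{x_{ij}x_{il}}.
\]
Dividing \eqref{eq:ptolemy} by $x_{ij}x_{ik}x_{il}$ shows that an exact function satisfies
\begin{equation}\label{eq:additive}
h_i(j,l)=h_i(j,k)+h_i(k,l).
\end{equation}

If $I$ is the vertex set of a convex polygon, we speak of sides and diagonals. The values on the sides and on the diagonals of any one triangulation may be chosen freely in $\RR_{>0}$, and they determine a unique exact function. The coordinate changes between triangulations are smooth \cite{Pe,FT}.

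\subsection{Strict functions from hyperbolic groups}
Let $\Prob_R(\Gamma)$ be the set of probability measures on $\Gamma$ whose support has $d$-diameter at most $R$. It is the realization of a simplicial complex with vertex set $\Gamma$. For $\mu,\nu\in\Prob_R(\Gamma)$ put
\[
d(\mu,\nu)=\sum_{g,g'}\mu(g)\nu(g')d(g,g').
\]
This is symmetric, $\Gamma$-invariant and satisfies the triangle inequality. Once $R$ is chosen we always put
\[
\eps=\tfrac12e^{-8R}.
\]

\begin{lemma}\label{lem:strict}
For any family $(\mu_i)_{i\in I}$ in $\Prob_R(\Gamma)$ the function $\lambda_{ij}=e^{\eps d(\mu_i,\mu_j)}$ is strict, and it satisfies $\lambda_{jk}\le\lambda_{ij}\lambda_{ik}$.
\end{lemma}

\begin{proof}
The second claim is the triangle inequality. For the first, choose independent random elements $g_i,g_j,g_k,g_l$ with the given laws and put
\[
a=d(g_i,g_k)+d(g_j,g_l),\quad b=d(g_i,g_j)+d(g_k,g_l),\quad c=d(g_i,g_l)+d(g_j,g_k).
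\]
Each of $a,b,c$ stays within $4R$ of its mean $\bar a,\bar b,\bar c$. By symmetry we may assume $q:=e^{\bar c-\bar b}\le1$. By (H1),
\[
a-b\le\log(1+e^{c-b})\le e^{c-b}\le e^{8R}q.
\]
Taking means gives
\[
\eps(\bar a-\bar b)\le q/2<\log(1+q)\le\log(1+q^\eps),
\]
that is, $e^{\eps\bar a}<e^{\eps\bar b}+e^{\eps\bar c}$.
\end{proof}

\subsection{Polygons}
Fix a convex $k$-gon. The strict functions on its vertices form an open subset $\Omega$ of a Euclidean space. Let $W$ be the manifold of pairs $(\lambda,x)$ such that $\lambda\in\Omega$, $x$ is exact, and $x=\lambda$ on the sides. Every triangulation gives a diffeomorphism $W\cong\Omega\times\RR^{k-3}$, the last coordinates being $\log x_e$ for the diagonals $e$ of the triangulation. Let $W^+\subset W$ be the subset where $x\ge\lambda$ on all diagonals of the polygon.

\begin{proposition}\label{prop:polygon}
There is a continuous retraction $\rho:W\to W^+$ which does not change $\lambda$.
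\end{proposition}

\begin{proof}
We may assume $k\ge4$. Put
\[
r(\lambda,x)=\min_e\log(x_e/\lambda_e),
\]
where $e$ runs over all diagonals, so that $W^+=\{r\ge0\}$. Call a diagonal \emph{minimal} at a point of $W$ if it attains this minimum.

\smallskip
\emph{Where $r\le0$, minimal diagonals do not cross.} At such a point $x\ge e^r\lambda$ holds on the sides as well as on the diagonals. If $a,b,c,d$ are in cyclic order and $ac$, $bd$ are both minimal, then
\[
x_{ac}x_{bd}=e^{2r}\lambda_{ac}\lambda_{bd}<e^{2r}(\lambda_{ab}\lambda_{cd}+\lambda_{ad}\lambda_{bc})\le x_{ab}x_{cd}+x_{ad}x_{bc}.
\]
This contradicts the exactness of $x$.

\smallskip
\emph{For fixed $\lambda$ and $r_0$, the set of $x$ with $r(\lambda,x)\ge r_0$ is compact.} The set is closed, and all values of $x$ are bounded below on it. By \eqref{eq:additive}, each $h_i(j,l)$ is a sum of terms $x_{m,m+1}/(x_{im}x_{i,m+1})$. The numerators are sides, hence fixed, so $h_i(j,l)$ is bounded above. For a diagonal $jl$ we have
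\[
x_{jl}=h_{j-1}(j,l)\,x_{j-1,j}\,x_{j-1,l}.
\]
Lowering the first index repeatedly until a side is reached, we see that $x_{jl}$ is bounded above.

\smallskip
Now let $w\in W$ be a point with $r(w)\le0$. By the first claim there is a triangulation containing all diagonals which are minimal at $w$. Consider the vector field which keeps $\lambda$ fixed and increases all the coordinates $\log x_e$ of this triangulation at unit speed. Every diagonal which is minimal at a point close to $w$ is minimal at $w$. So on a neighborhood of $w$ this field increases $\log x_e$ at unit speed for every minimal $e$. Combine these fields, and the zero field on $\{r>0\}$, by a partition of unity. The result is a smooth vector field $\xi$ on $W$ which preserves $\lambda$ and satisfies
\[
\xi(\log x_e)=1\qquad\text{wherever $r\le0$ and $e$ is minimal.}
\]
Along a trajectory of $\xi$ the function $r$ is continuous, and it has right derivative $1$ as long as $r\le0$. By the second claim, the trajectory starting at a point $w$ with $r(w)<0$ exists up to time $-r(w)$, when it reaches $W^+$. Define $\rho(w)$ by following $\xi$ from $w$ for time $\max(0,-r(w))$.
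\end{proof}

\section{Arc systems}

\subsection{Filling arc systems}
Choose a finite set $V\subset\Sigma$ as follows. If $\partial\Sigma\ne\emptyset$ it has one point on each boundary component. If $\Sigma$ is closed it is a single point. Put $\Sigma^\circ=\Sigma-V$ and $\pi^\circ=\pi_1\Sigma^\circ$. We regard homomorphisms from $\pi_1\Sigma$ as homomorphisms from the free group $\pi^\circ$.

An \emph{arc} has its end points in $V$, is otherwise embedded in the interior of $\Sigma^\circ$, and does not cut off a disk which meets $V$ only in these end points. An \emph{arc system} is a set of disjoint, pairwise non-isotopic arcs, taken up to isotopy. It is \emph{filling} if it cuts $\Sigma$ into polygons. The maximal arc systems are the ideal triangulations, and they all have the same number $N$ of triangles. Let $\Ascr$ be the poset of filling arc systems, ordered by inclusion. The following is well known.

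\begin{lemma}\label{lem:arcs}
The realization $|\Ascr|$ is contractible.
\end{lemma}

\begin{proof}
We prove this for $\Sigma$ and for all the connected marked surfaces obtained by cutting it along arcs, by induction on the number of arcs in a triangulation. All these surfaces have marked points on every boundary component. For a polygon the empty system is a least element. For any other such surface the poset of all non-empty arc systems is contractible \cite{Ha}. The filling systems which contain a given non-empty system $A$ form the product of the posets attached to the pieces of the surface cut along $A$. This product is contractible by induction, and Quillen's fiber lemma finishes the proof.
\end{proof}

\subsection{Lambda lengths}\label{sec:lambda}
We recall some facts from \cite{Pe,FT}. Give $\Sigma^\circ$ a hyperbolic structure with geodesic boundary in which the points of $V$ are ideal. Its universal cover has a cyclically ordered set $\widetilde V$ of ideal vertices, on which $\pi^\circ$ acts. A filling arc system lifts to a tiling by finite ideal polygons, which we call its \emph{tiles}.

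Assign arbitrary positive numbers to the arcs of an ideal triangulation and to the components of $\partial\Sigma-V$. This assignment extends uniquely to a $\pi^\circ$-invariant exact function $x$ on $\widetilde V$. Such a function is the lambda length function of a hyperbolic structure as above, decorated with a horocycle at each point of $V$. Concretely, there are a holonomy representation $\pi^\circ\to\operatorname{PSL}_2(\RR)$ and an equivariant family of non-zero vectors $p_u\in\RR^2/\pm1$, $u\in\widetilde V$, with
\begin{equation}\label{eq:det}
x(u,w)=|\det(p_u,p_w)|.
\end{equation}
The holonomy matrices are Laurent polynomials in the assigned numbers.

Let $\Tscr$ be the Teichm\"uller space of complete hyperbolic structures on the interior of $\Sigma^\circ$, where each end may be a cusp or a funnel. We write $\ell_X(\gamma)$ for the translation length of $\gamma\in\pi^\circ$ in $X\in\Tscr$. The holonomy of $x$ defines a point $X(x)\in\Tscr$ which depends continuously on $x$.

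For each $v\in V$ fix a lift $\tilde v\in\widetilde V$ and let $\gamma_v\in\pi^\circ$ be the corresponding positively oriented peripheral element. If $\Sigma$ is closed then $\gamma_v$ fixes $\tilde v$. Otherwise $\gamma_v^{-1}\tilde v$, $\tilde v$, $\gamma_v\tilde v$ are consecutive vertices along the boundary of the universal cover.

\subsection{Hyperbolic structures associated to a homomorphism}
Let $f:\pi_1\Sigma\to\Gamma$ be any homomorphism and put $c_v=f(\gamma_v)$. Thus $c_v=1$ if $\Sigma$ is closed.

\begin{definition}
An \emph{$(R,M)$-placement} for $f$ is an $f$-equivariant map $\mu:\widetilde V\to\Prob_R(\Gamma)$ with $d(\mu_{\tilde v},c_v\mu_{\tilde v})\le M$ for all $v\in V$. We put
\[
\lambda_\mu(u,w)=e^{\eps d(\mu_u,\mu_w)}.
\]
For $A\in\Ascr$, a $\pi^\circ$-invariant exact function $x$ is \emph{adapted to $(A,\mu)$} if $x=\lambda_\mu$ on the sides of the tiles of $A$ and $x\ge\lambda_\mu$ on their diagonals.
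\end{definition}

A placement is determined by the measures $\mu_{\tilde v}$, and these may be chosen freely subject to the two bounds. The function $\lambda_\mu$ is $\pi^\circ$-invariant, and it is strict by Lemma \ref{lem:strict}. If $A$ is a triangulation then there is exactly one function adapted to $(A,\mu)$.

Given $R$ and $M$, put $L=2\eps M+2\log(3N^2)$ and
\[
\Dscr_f=\{X\in\Tscr\mid \ell_X(\gamma)\ge2\eps|f(\gamma)|\text{ for all }\gamma\in\pi^\circ,\ \ \ell_X(\gamma_v)\le L\text{ for all }v\in V\}.
\]
This set depends only on $[f]$, $R$ and $M$.

\begin{proposition}\label{prop:adapted}
If $\mu$ is an $(R,M)$-placement and $x$ is adapted to $(A,\mu)$, then $X(x)\in\Dscr_f$.
\end{proposition}

\begin{proof}
Write $\lambda=\lambda_\mu$ and $X=X(x)$. We first show that $x_{uw}\ge\lambda_{uw}$ for all distinct $u,w\in\widetilde V$, by induction on the number of lifted arcs of $A$ which cross $uw$. If there are none, then $u$ and $w$ are vertices of one tile and the inequality holds by definition. Otherwise let $ab$ be such an arc. Any lifted arc which crosses one of $ua$, $ub$, $wa$, $wb$ is different from $ab$ and does not cross $ab$, so it crosses $uw$. Hence the induction hypothesis applies to these four pairs. Since $x_{ab}=\lambda_{ab}$ we get
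\[
x_{uw}\lambda_{ab}=x_{ua}x_{wb}+x_{ub}x_{wa}\ge\lambda_{ua}\lambda_{wb}+\lambda_{ub}\lambda_{wa}>\lambda_{uw}\lambda_{ab},
\]
as required.

Let $\gamma\in\pi^\circ$ be such that $f(\gamma)$ has infinite order, and let $u\in\widetilde V$. No power of $\gamma$ fixes $u$. By \eqref{eq:det}, $x(u,\gamma^mu)$ is at most a constant times the norm of the holonomy of $\gamma^m$. Therefore
\[
\tfrac12\ell_X(\gamma)\ge\limsup_m\tfrac1m\log x(u,\gamma^mu)\ge\lim_m\tfrac1m\log\lambda(u,\gamma^mu)=\eps|f(\gamma)|.
\]

It remains to bound $\ell_X(\gamma_v)$. It is zero if $\Sigma$ is closed. Otherwise write $u=\tilde v$ and $\gamma=\gamma_v$. By \eqref{eq:det} and the Cayley--Hamilton identity,
\[
2\cosh\frac{\ell_X(\gamma)}2=\frac{x(\gamma^{-1}u,\gamma u)}{x(u,\gamma u)}=h_u(\gamma u,\gamma^{-1}u)\,x(u,\gamma u).
\]
The pair $u,\gamma u$ is a side of a tile, so $x(u,\gamma u)=\lambda(u,\gamma u)\le e^{\eps M}$. By \eqref{eq:additive}, $h_u(\gamma u,\gamma^{-1}u)$ is the sum of the numbers $h_u(a,b)$, where $ab$ runs over those sides of tiles at $u$ which do not contain $u$. There are at most $3N$ tiles at $u$ and each has at most $N$ such sides. For each of them Lemma \ref{lem:strict} gives
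\[
h_u(a,b)=\frac{\lambda_{ab}}{x_{ua}x_{ub}}\le\frac{\lambda_{ab}}{\lambda_{ua}\lambda_{ub}}\le1.
\]
Hence $e^{\ell_X(\gamma)/2}\le3N^2e^{\eps M}$.
\end{proof}

\section{Compatibility with the mapping class group action}

\subsection{The group of symmetries of a homomorphism}\label{sec:G}
Let $\Mod(\Sigma,V)$ be the mapping class group of $\Sigma$ fixing $V$ pointwise. It maps onto $\PMod(\Sigma)$. The kernel is $\pi_1\Sigma$ if $\Sigma$ is closed, and it is the free abelian group of boundary twists otherwise \cite{FM}.

Let $\Mod^\circ$ be the pure mapping class group of the interior of $\Sigma^\circ$. Thus $\Mod^\circ=\Mod(\Sigma,V)$ if $\Sigma$ is closed and $\Mod^\circ=\PMod(\Sigma)$ otherwise. This group acts on $\Tscr$, and $\phi\Dscr_f=\Dscr_{\phi f}$.

Consider the group of pairs $(\tilde\phi,g)$, where $\tilde\phi$ is a lift of an element of $\Mod(\Sigma,V)$ to the universal cover of $\Sigma^\circ$ and $g\in\Gamma$ satisfies
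\[
f(\tilde\phi\gamma\tilde\phi^{-1})=gf(\gamma)g^{-1}\qquad(\gamma\in\pi^\circ).
\]
Let $G$ be its quotient by the normal subgroup of pairs $(\gamma,f(\gamma))$, $\gamma\in\pi^\circ$. There is an exact sequence
\[
1\to Z(f(\pi^\circ))\to G\to\Stab_{\Mod(\Sigma,V)}[f]\to1.
\]
By (H3) it follows that the two surjections
\begin{equation}\label{eq:surj}
G\to\Stab_{\Mod^\circ}[f],\qquad G\to\Stab_{\PMod(\Sigma)}[f]
\end{equation}
have kernels of type $F_\infty$.

The group $G$ acts on $\Ascr$, on $\pi^\circ$-invariant functions of pairs by $x\mapsto x\circ\tilde\phi^{-1}$, and on placements by $\mu\mapsto g\mu\tilde\phi^{-1}$. The maps $\mu\mapsto\lambda_\mu$ and $x\mapsto X(x)$ are equivariant, and the relation of being adapted is preserved.

\subsection{Families}

\begin{proposition}\label{prop:family}
Let $Y$ be a regular CW complex on which a subgroup $H\subset G$ acts, permuting the cells freely. Assume given, $H$-equivariantly,
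\begin{enumerate}
\item a system $A_\sigma\in\Ascr$ for each cell $\sigma$, such that $A_\sigma\subset A_{\sigma'}$ whenever $\sigma'$ is a face of $\sigma$;
\item a continuous family $(\mu^y)_{y\in Y}$ of $(R,M)$-placements.
\end{enumerate}
Then there is a continuous $H$-equivariant family $(x^y)_{y\in Y}$ such that $x^y$ is adapted to $(A_\sigma,\mu^y)$ whenever $y\in\sigma$. In particular $y\mapsto X(x^y)$ is an $H$-map $Y\to\Dscr_f$.
\end{proposition}

\begin{proof}
We use induction over the skeleta. As $H$ permutes the cells freely, it is enough to extend the family from $\partial\sigma$ to $\sigma$ for one cell $\sigma$ in each orbit.

Let $y\in\partial\sigma$. Then $x^y$ is adapted to $(A_{\sigma'},\mu^y)$ for some $A_{\sigma'}\supset A_\sigma$. So $x^y=\lambda_{\mu^y}$ on the sides of the tiles of $A_\sigma$. Moreover $x^y\ge\lambda_{\mu^y}$ on all pairs, by the first paragraph of the proof of Proposition \ref{prop:adapted}. Hence $x^y$ is adapted to $(A_\sigma,\mu^y)$.

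Choose one tile of $A_\sigma$ in each $\pi^\circ$-orbit. If the tile has $k$ vertices, then restricting $(\lambda_{\mu^y},x^y)$ to them gives a map
\[
\partial\sigma\to W^+\subset W\cong\Omega\times\RR^{k-3}.
\]
Its first component extends to $\sigma$ by $y\mapsto\lambda_{\mu^y}$. Its second component extends because $\RR^{k-3}$ is contractible. Composing with the retraction of Proposition \ref{prop:polygon}, we obtain an extension $\sigma\to W^+$ whose first component is still $\lambda_{\mu^y}$.

Transport the resulting exact functions to all tiles by $\pi^\circ$. They agree on common sides, where they equal $\lambda_{\mu^y}$. Completing $A_\sigma$ to a triangulation, we see from \S\ref{sec:lambda} that they are the restrictions of a unique invariant exact function $x^y$ on $\widetilde V$. It depends continuously on $y\in\sigma$ and is adapted to $(A_\sigma,\mu^y)$. By uniqueness it is the given function when $y\in\partial\sigma$.
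\end{proof}

\begin{corollary}\label{cor:map}
For suitable $R$ and $M$ there are a contractible CW complex $Y$, whose cells are permuted freely by $G$, and a $G$-map $Y\to\Dscr_f$.
\end{corollary}

\begin{proof}
For $v\in V$ let $P_v$ be a contractible Rips complex of the hyperbolic group $Z(c_v)$. We view its points as probability measures on $Z(c_v)\subset\Gamma$. It has finitely many $Z(c_v)$-orbits of simplices, so $P_v\subset\Prob_R(\Gamma)$ for large $R$. Since $d(z,c_vz)=d(1,c_v)$ for $z\in Z(c_v)$, the product $P=\prod_vP_v$ is a set of $(R,M)$-placements with $M=R+\max_vd(1,c_v)$.

The set $P$ is $G$-invariant. Indeed, for a given $v$, any element of $G$ has a representative $(\tilde\phi,g)$ with $\tilde\phi\tilde v=\tilde v$. Then $\tilde\phi$ commutes with $\gamma_v$, so $g\in Z(c_v)$, and the action on the factor $P_v$ is translation by $g$.

Let $E$ be a contractible simplicial complex whose simplices are permuted freely by $G$, for instance the infinite join of copies of $G$. Put
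\[
Y=E\times|\Ascr|\times P.
\]
This is contractible by Lemma \ref{lem:arcs}. To a cell whose middle factor is the chain $A_0\subset\cdots\subset A_m$ assign the system $A_0$, and let $\mu^y$ be the last coordinate of $y$. Now apply Proposition \ref{prop:family}.
\end{proof}

\section{Proof of Theorem \ref{th:main}\eqref{it:m1} and \eqref{it:m2}}\label{sec:proof}

\subsection{The effect of incompressibility}\label{sec:thick}
Fix a free basis $S$ of $\pi^\circ$ and a finite filling collection of simple closed curves in the interior of $\Sigma^\circ$. Let $U_B\subset\Tscr$ be the open set on which these curves and the elements of $S\cup S^2$ all have length less than $B$. We use Mumford's compactness theorem and the properness of the action on $\Tscr$ in the following standard form.
\begin{enumerate}
\item[(T1)] For $\eta,L>0$ there is a $B$ with the following property. If all peripheral lengths of $X\in\Tscr$ are at most $L$ and all essential simple closed curves have length at least $\eta$, then $X\in\Mod^\circ\cdot U_B$.
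\item[(T2)] For every $B$ there is a finite set $\Phi\subset\Mod^\circ$ which contains all $\phi$ with $\phi U_B\cap U_B\ne\emptyset$.
\end{enumerate}
The usual proofs show that $B$ and $\Phi$ can be computed, which we need in \S\ref{sec:algo}. For (T1), $X$ has a pants decomposition whose lengths are bounded explicitly in terms of $L$ and the topology \cite[Ch.~5]{Bu}, \cite{Pa}. So a translate of $X$ lies in one of finitely many explicit boxes in Fenchel--Nielsen coordinates, and on these boxes the traces of our finitely many curves are explicitly bounded. For (T2), the collar lemma \cite[Ch.~4]{Bu} bounds the intersection numbers between the filling collection and its image under $\phi$. The finitely many mapping classes which satisfy such a bound can be listed.

\begin{lemma}\label{lem:finite}
Fix $R$ and $M$. Let $B$ be at least as large as the constant of {\rm(T1)} for $L$ and $\eta=2\eps\tau$. There is a finite set $\Vscr$ of conjugacy classes of homomorphisms $\pi^\circ\to\Gamma$, computable from $R$ and $B$, such that for every incompressible $f$:
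\begin{enumerate}
\item the sets $\psi U_B$, $\psi\in\Mod^\circ$, cover $\Dscr_f$;
\item if $\psi U_B$ meets $\Dscr_f$ then $\psi^{-1}[f]\in\Vscr$.
\end{enumerate}
\end{lemma}

\begin{proof}
An essential simple closed curve $\alpha$ in the interior of $\Sigma^\circ$ is still essential in $\Sigma$, because at most one interior point has been removed. By (H2) we have $\ell_X(\alpha)\ge2\eps|f(\alpha)|\ge\eta$ for all $X\in\Dscr_f$. Hence the first claim follows from (T1).

If $\psi U_B$ meets $\Dscr_f$ and $[f_1]=\psi^{-1}[f]$, then $U_B$ meets $\Dscr_{f_1}$. So $|f_1(s)|\le B/2\eps$ for all $s\in S\cup S^2$. By (H4) a conjugate of $f_1$ sends $S$ to elements of word length at most $C$, where $C$ depends only on $B/2\eps$. Let $\Vscr$ consist of the classes of all homomorphisms with this last property.
\end{proof}

\subsection{The proof}

\begin{proof}[Proof of Theorem \ref{th:main}\eqref{it:m1}]
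Take $R$, $M$ and $Y\to\Dscr_f$ from Corollary \ref{cor:map}, and $B$ as in Lemma \ref{lem:finite}. Put $\bar G=\Stab_{\Mod^\circ}[f]$ and
\[
\Psi=\{\psi\in\Mod^\circ\mid\psi U_B\cap\Dscr_f\ne\emptyset\}.
\]
This set is invariant under left multiplication by $\bar G$. Two of its elements lie in the same $\bar G$-orbit exactly when they give the same class $\psi^{-1}[f]$. By Lemma \ref{lem:finite} there are finitely many orbits.

Let $\Nscr$ be the nerve of the family $(\psi U_B)_{\psi\in\Psi}$. It is locally finite by (T2), and $\bar G$ acts freely on its vertex set $\Psi$ with finitely many orbits. Hence $\bar G$ acts on $\Nscr$ with finite stabilizers and finitely many orbits of simplices. By \eqref{eq:surj}, the simplex stabilizers in $G$ are of type $F_\infty$.

Choose a continuous function $\Tscr\to[0,1]$ which is positive exactly on $U_B$. Its translates by $\Psi$, divided by their sum, form a $\bar G$-equivariant partition of unity on $\Dscr_f$. This gives a $G$-map $\Dscr_f\to\Nscr$, and hence a $G$-map $Y\to\Nscr$. By Lemma \ref{lem:dominate}, $G$ is of type $F_\infty$. By \eqref{eq:surj} and \S\ref{sec:fin}, so are $\Stab_{\PMod(\Sigma)}[f]$ and $\Stab_{\Mod(\Sigma)}[f]$. The last assertion follows from Lemma \ref{lem:typeF}.
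\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}\eqref{it:m2}]
Choose $M$ such that each prescribed conjugacy class contains an element $c$ with $d(1,c)\le M$. Every $f$ under consideration then has a $(0,M)$-placement. Applying Proposition \ref{prop:adapted} to this placement and any triangulation shows that $\Dscr_f\ne\emptyset$. By Lemma \ref{lem:finite} the orbit of $[f]$ meets the finite set $\Vscr$, which does not depend on $f$.
\end{proof}

\subsection{Tuples and surface subgroups}\label{sec:tuples}

\begin{proof}[Proof of Theorem \ref{th:hurwitz}\eqref{it:h1} and \eqref{it:h2}]
Let $t$ be incompressible with product $c$, and put
\[
O=\{gtg^{-1}\mid g\in Z(c)\},\qquad H=\{b\in B_n\mid bt\in O\}.
\]
The Hurwitz action preserves products and commutes with conjugation. So $H$ is the stabilizer of $[f_t]$ in $B_n$, and it acts on $O$. By \S\ref{sec:hurwitz}, $H/\langle\Delta^2\rangle$ has finite index in $\Stab_{\Mod(\Sigma)}[f_t]$. Thus $H$ is of type $F_\infty$.

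Since $\Delta^2$ acts on $O$ by conjugation by $c$, the set $O/\langle\Delta^2\rangle$ has at most $[Z(c):\langle c\rangle]$ elements. This number is finite by (H3). Hence
\[
H_0=\Stab_{B_n}(t)\cdot\langle\Delta^2\rangle
\]
has finite index in $H$. Either $\Stab_{B_n}(t)$ has finite index in $H_0$, or it is isomorphic to $H_0/\langle\Delta^2\rangle$. In both cases it is of type $F_\infty$. As $B_n$ is torsion free, \eqref{it:h1} follows from Lemma \ref{lem:typeF}.

By Theorem \ref{th:main}\eqref{it:m2}, the tuples in \eqref{it:h2} fall into finitely many classes under braids and simultaneous conjugation. Each class contains at most $[Z(c):\langle c\rangle]$ Hurwitz orbits with product $c$. This proves \eqref{it:h2}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:normalizer}]
The inclusion $f:K=\pi_1\Sigma\to\Gamma$ is incompressible. Let $K^+$ be the subgroup of the normalizer, of index at most two, which acts on $K$ preserving the orientation. By the Dehn--Nielsen--Baer theorem we have a homomorphism $K^+\to\Mod(\Sigma)$. Its image is the stabilizer of $[f]$ and its kernel is $K\times Z(K)$. Both are of type $F_\infty$.
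\end{proof}

\section{The algorithm}\label{sec:algo}

\subsection{Description of the algorithm}
The constants attached to $\Gamma$ in \S\ref{sec:hyp} are regarded as known. The metric $d$ itself is never evaluated, since upper bounds in terms of word length suffice.

We solve the problem of Theorem \ref{th:main}\eqref{it:m3} for the group $\Mod^\circ$. This solves it for the quotient $\PMod(\Sigma)$. For a larger subgroup of $\Mod(\Sigma)$ one then runs through finitely many coset representatives.

Let $f,f'$ be incompressible and fix an ideal triangulation $T$. Let $\mu$ and $\mu'$ be the placements for $f$ and $f'$ which send every $\tilde v$ to the point mass at $1$. Let $X,X'\in\Tscr$ be the holonomies of the functions adapted to $(T,\mu)$ and $(T,\mu')$. The algorithm has three steps.

\begin{enumerate}
\item Let $R$ bound the $d$-length of the generators of $\Gamma$, and let $m$ bound the word lengths of all $f(\gamma_v)$ and $f'(\gamma_v)$. Two geodesics in the Cayley graph whose corresponding end points are within distance $m$ stay, at equal times, within a distance which is computable from $m$ and the hyperbolicity constant. We may therefore compute $M$ with the following property. If $c\in\Gamma$ moves both ends of a geodesic by at most $m$ in the word metric, then $d(\nu,c\nu)\le M$ for every probability measure $\nu$ supported on a vertex, or on two consecutive vertices, of this geodesic.

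\item Compute $B$ as in Lemma \ref{lem:finite}, and so large that $X,X'\in U_B$. This is possible because the lambda lengths which define $X$ and $X'$ lie between $1$ and a computable bound. Compute $\Vscr$ and $\Phi$.

\item Using (H5), construct the finite graph with vertex set $\Vscr$ which has an edge labeled $\phi$ from $[f_1]$ to $\phi[f_1]$ whenever $\phi\in\Phi^{\pm1}$ and both classes lie in $\Vscr$.
\end{enumerate}

By Proposition \ref{prop:adapted} and Lemma \ref{lem:finite}, $[f]$ and $[f']$ are vertices of this graph. The \emph{label} of a path is the composition of the labels of its edges.

\begin{proposition}\label{prop:graph}
The labels of the paths from $[f]$ to $[f']$ are exactly the elements $\phi\in\Mod^\circ$ with $\phi[f]=[f']$.
\end{proposition}

Hence $[f]$ and $[f']$ lie in the same orbit if and only if they lie in the same component of the graph. Taking $f'=f$, the labels of a set of generators of the fundamental group of the graph at $[f]$ generate the stabilizer. So Proposition \ref{prop:graph} implies Theorem \ref{th:main}\eqref{it:m3}.

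\subsection{Why the algorithm works}

\begin{proof}[Proof of Proposition \ref{prop:graph}]
The label of a path clearly takes its first vertex to its last one. Conversely assume $\phi[f]=[f']$, and lift $\phi$ to $\Mod(\Sigma,V)$. Pulling back $(T,\mu')$ by $\phi$ and translating by a conjugating element, we get a triangulation $T''$ and a placement $\mu''$ for $f$ by point masses. The function adapted to $(T'',\mu'')$ has holonomy $\phi^{-1}X'$.

The element $c_v$ moves both $\mu_{\tilde v}$ and $\mu''_{\tilde v}$ by at most $m$ in the word metric. Moving along geodesics between these points gives a path of $(R,M)$-placements from $\mu$ to $\mu''$. By Lemma \ref{lem:arcs} there is also an edge path in $|\Ascr|$ from $T$ to $T''$. Apply Proposition \ref{prop:family} to these two paths, with $H$ trivial and $Y$ a subdivided interval, assigning to each edge the smaller of its two systems. At the two ends the adapted function is unique. So we obtain a path in $\Dscr_f$ from $X$ to $\phi^{-1}X'$.

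By Lemma \ref{lem:finite} this path is covered by translates of $U_B$. Hence there are elements
\[
1=\psi_0,\ \psi_1,\ \ldots,\ \psi_k=\phi^{-1}
\]
such that each $\psi_iU_B$ meets $\Dscr_f$ and $\psi_iU_B\cap\psi_{i+1}U_B\ne\emptyset$. The classes $\psi_i^{-1}[f]$ lie in $\Vscr$, and $\psi_{i+1}^{-1}\psi_i\in\Phi$. They form a path from $[f]$ to $[f']$ with label $\phi$.
\end{proof}

\subsection{The algorithm for tuples}

\begin{proof}[Proof of Theorem \ref{th:hurwitz}\eqref{it:h3}]
We use the notation of \S\ref{sec:tuples}. If $t$ and $t'$ have different products, or if $[f_t]$ and $[f_{t'}]$ lie in different $B_n$-orbits, the answer is negative. Otherwise Theorem \ref{th:main}\eqref{it:m3} provides a braid which moves $t'$ into $O$, so we may assume $t'\in O$. It also provides generators of $H$. It remains to compute the $H$-orbit of $t$ in the finite set $O/\langle\Delta^2\rangle$. For this we only need to test equality in that set.

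Given $s,s'\in O$, use (H5) to find $g$ with $s'=gsg^{-1}$, as well as generators of $Z(s)$. All these elements lie in $Z(c)$. Membership in $\langle c\rangle$ is decidable, since $d(1,c^k)\ge|k|\tau$. So we can list the finite orbit of the coset $\langle c\rangle g$ under right multiplication by $Z(s)$. The tuples $s$ and $s'$ are conjugate by a power of $c$ if and only if this orbit contains the trivial coset.

Finally, Schreier's lemma gives generators of $H_0$, which is the stabilizer of the class of $t$ in $O/\langle\Delta^2\rangle$. After multiplying each of them by a suitable power of $\Delta^2$ they fix $t$. Together with $\Stab_{B_n}(t)\cap\langle\Delta^2\rangle$ they generate $\Stab_{B_n}(t)$. The last intersection corresponds to $Z(t)\cap\langle c\rangle$. This is the stabilizer in $Z(t)$ of the trivial coset, so it is again computed by Schreier's lemma.
\end{proof}

\section{The hypotheses cannot be dropped}\label{sec:sharp}

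Both examples below rest on the following observation. Assume $t_{n-1}t_n=1$. Dragging the last two points together along a loop in the complement of the other points leaves $t_1,\ldots,t_{n-2}$ unchanged, and it conjugates $t_{n-1}$ and $t_n$ by the image of the loop. Every element of $\langle t_1,\ldots,t_{n-2}\rangle$ occurs as such a conjugator.

\begin{example}\label{ex:infgen}
Let $\Gamma_0=\langle x,y\mid x^2=y^3=1\rangle$, $\Gamma=\Gamma_0\ast\langle z\rangle$ and $t=(x,y,z,z^{-1})$. We claim that the stabilizer of $t$ in $B_4$ is not finitely generated.

A braid $b$ which fixes $t$ is pure, since the entries are pairwise non-conjugate. Killing $z$ shows that the braid formed by the first two strands fixes $(x,y)$. It acts by conjugation by a power of $xy$, so it is trivial. Therefore forgetting the fourth strand maps the stabilizer to the kernel of the map $P_3\to P_2$ of pure braid groups. This kernel is the free group $F_2$ of loops of the third point around the first two.

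The braid $b$ conjugates the third entry by an element whose image in $\Gamma_0$ is the image of this loop. That element centralizes $z$, so it is a power of $z$. Hence the loop lies in $K=\ker(F_2\to\Gamma_0)$. By the observation above every element of $K$ occurs. So the stabilizer maps onto $K$, which is a non-trivial normal subgroup of infinite index in $F_2$ and therefore is not finitely generated.
\end{example}

\begin{example}\label{ex:undec}
By the Rips construction \cite{Ri} there are a hyperbolic group $\Gamma_0$ and a normal subgroup $K=\langle a_1,\ldots,a_m\rangle$ such that $\Gamma_0/K$ has unsolvable word problem. Put $\Gamma=\Gamma_0\ast\langle z\rangle$ and, for $g\in\Gamma_0$,
\[
t_g=(a_1,\ldots,a_m,gzg^{-1},gz^{-1}g^{-1}).
\]
If $g\in K$ then $t_g$ lies in the orbit of $t_1$ by the observation above. Conversely the orbit of the image of $t_1$ in $(\Gamma_0/K)\ast\langle z\rangle$ consists of the permutations of $(1,\ldots,1,z,z^{-1})$. So $t_g$ lies in the orbit of $t_1$ only if $g\in K$. Hence Hurwitz equivalence over $\Gamma$ is undecidable.
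\end{example}

In both examples one may replace each entry $s$ by $(s,1)\in\Gamma\times\ZZ$. This changes neither the stabilizers nor the relation of Hurwitz equivalence, and it makes the tuples incompressible. So Theorem \ref{th:hurwitz}\eqref{it:h1} and \eqref{it:h3} also fail for products of hyperbolic groups with $\ZZ$.

\begin{thebibliography}{99}

\bibitem{BB} A.~Bartels and M.~Bestvina, \emph{The Farrell--Jones conjecture for mapping class groups}, Invent. Math. \textbf{215} (2019), 651--712.

\bibitem{BDM} R.~Boyd, M.~Dougherty, J.~McCammond, R.~Morris-Wright, C.~Postel-Vinay, and M.~Soergel, \emph{The geometry of the pure Hurwitz action}, arXiv:2612.30982.

\bibitem{BF} E.~Breuillard and K.~Fujiwara, \emph{On the joint spectral radius for isometries of non-positively curved spaces and uniform growth}, Ann. Inst. Fourier \textbf{71} (2021), 317--391.

\bibitem{BH} M.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Grundlehren Math. Wiss., vol.~319, Springer, 1999.

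\bibitem{BuH} D.~Buckley and D.~Holt, \emph{The conjugacy problem in hyperbolic groups for finite lists of group elements}, Internat. J. Algebra Comput. \textbf{23} (2013), 1127--1150.

\bibitem{Bu} P.~Buser, \emph{Geometry and spectra of compact Riemann surfaces}, Progr. Math., vol.~106, Birkh\"auser, 1992.

\bibitem{Ca} R.~Canary, \emph{A covering theorem for hyperbolic $3$-manifolds and its applications}, Topology \textbf{35} (1996), 751--778.

\bibitem{De} T.~Delzant, \emph{L'image d'un groupe dans un groupe hyperbolique}, Comment. Math. Helv. \textbf{70} (1995), 267--284.

\bibitem{DT} B.~Deroin and N.~Tholozan, \emph{Dominating surface group representations by Fuchsian ones}, Int. Math. Res. Not. (2016), no.~13, 4145--4166.

\bibitem{FM} B.~Farb and D.~Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem{FT} S.~Fomin and D.~Thurston, \emph{Cluster algebras and triangulated surfaces. Part II: Lambda lengths}, Mem. Amer. Math. Soc. \textbf{255} (2018), no.~1223.

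\bibitem{Ge} R.~Geoghegan, \emph{Topological methods in group theory}, Grad. Texts in Math., vol.~243, Springer, 2008.

\bibitem{Gr} M.~Gromov, \emph{Hyperbolic groups}, Essays in group theory, Math. Sci. Res. Inst. Publ., vol.~8, Springer, 1987, pp.~75--263.

\bibitem{GKW} F.~Gu\'eritaud, F.~Kassel, and M.~Wolff, \emph{Compact anti-de Sitter $3$-manifolds and folded hyperbolic structures on surfaces}, Pacific J. Math. \textbf{275} (2015), 325--359.

\bibitem{Ha} A.~Hatcher, \emph{On triangulations of surfaces}, Topology Appl. \textbf{40} (1991), 189--194.

\bibitem{MP} M.~Magee and D.~Puder, \emph{Matrix group integrals, surfaces, and mapping class groups I: $U(n)$}, Invent. Math. \textbf{218} (2019), 341--411.

\bibitem{NS} B.~Nica and J.~\v Spakula, \emph{Strong hyperbolicity}, Groups Geom. Dyn. \textbf{10} (2016), 951--964.

\bibitem{NV} A.~Nordskova and M.~Van den Bergh, \emph{Subgroups of braid groups generated by Birman-Ko-Lee generators}, arXiv:2410.13544.

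\bibitem{Pa} H.~Parlier, \emph{A shorter note on shorter pants}, preprint, 2023.

\bibitem{Pe} R.~Penner, \emph{The decorated Teichm\"uller space of punctured surfaces}, Comm. Math. Phys. \textbf{113} (1987), 299--339.

\bibitem{Ri} E.~Rips, \emph{Subgroups of small cancellation groups}, Bull. London Math. Soc. \textbf{14} (1982), 45--47.

\bibitem{Tho} N.~Tholozan, \emph{Dominating surface group representations and deforming closed anti-de Sitter $3$-manifolds}, Geom. Topol. \textbf{21} (2017), 193--214.

\bibitem{Th} W.~Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes, 1979.

\bibitem{Wa} C.~T.~C. Wall, \emph{Finiteness conditions for CW-complexes}, Ann. of Math. (2) \textbf{81} (1965), 56--69.

\end{thebibliography}

\end{document}
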